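\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\title[Constant scalar curvature and finite topology]{Properly immersed hypersurfaces of constant scalar curvature and finite topology in four-dimensional Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study proper immersions of noncompact three-manifolds of finite topology into $\bR^4$ with constant positive scalar curvature. We prove that every end stays within a bounded distance of a ray, that there are at least two ends, and that the rotational hypersurfaces of Delaunay type are the only examples with exactly two. Three ends force an $O(2)$ symmetry, and four ends force a mirror symmetry. These are counterparts of theorems of Meeks and of Korevaar--Kusner--Solomon on embedded surfaces of constant mean curvature in $\bR^3$. We assume no embeddedness, no curvature bound and no asymptotic condition. The dimension is optimal. The proof combines the thinness of three-manifolds of positive scalar curvature with Alexandrov reflection in an immersed filling.
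\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a complete hypersurface of Euclidean space whose induced metric has constant scalar curvature $R>0$. The classification of such hypersurfaces goes back to Cheng and Yau \cite{CY}, who showed that only spheres and generalized cylinders occur if the sectional curvature is non-negative. For closed $M$, Yau \cite[Problem 31]{Yau} asked whether the curvature assumption could be dropped. Ros \cite{Ros} gave an affirmative answer for embeddings, and Yau, You and Zhang \cite{YYZ} recently did so for immersions.

Much less is known when $M$ is noncompact. In $\bR^4$, besides the cylinder $\bS^2\times\bR$, Leite \cite{Leite} found a one-parameter family of embedded, periodic, rotational examples. We call all of these, the cylinder included, \emph{Delaunay hypersurfaces}. They resemble the unduloids of constant mean curvature in $\bR^3$, and the unduloids are characterized by their topology. Indeed, for a noncompact properly embedded surface of finite topology and nonzero constant mean curvature, Meeks \cite{Meeks} proved that each end lies in a solid cylinder and that there are at least two ends. Korevaar, Kusner and Solomon \cite{KKS} then proved that a surface with exactly two ends is rotational.

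In this article, we consider the corresponding problem for the scalar curvature.

\begin{quote}
Let $M^3$ be a properly immersed hypersurface of $\bR^4$ with finite topology and constant positive scalar curvature. Are its ends cylindrically bounded? Can it have only one end? Must it be a Delaunay hypersurface if it has two?
\end{quote}

There are two reasons to single out $\bR^4$. First, it is the lowest dimension in which a complete hypersurface of constant positive scalar curvature can be noncompact. Second, it is the only dimension in which such an analogue can hold; see Remark \ref{sharp}.

Rosenberg \cite{Rosenberg} established the height estimates which make Alexandrov reflection available for embedded hypersurfaces of constant scalar curvature. However, a height estimate does not by itself prevent an end from spreading out in two or three directions. To our knowledge, the three questions have remained open even for embeddings. We answer them for immersions.

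\begin{theorem}\label{main}
Let $f:M\to\bR^4$ be a proper immersion of a connected noncompact three-manifold without boundary, with constant scalar curvature $R>0$. Suppose that $M$ has finite first Betti number and a finite number $k$ of ends. Then the following hold.
\begin{enumerate}
\item[(i)] Each end has a neighborhood whose image lies within distance $C_0R^{-1/2}$ of a ray, where $C_0$ is a universal constant.
\item[(ii)] We have $k\geq2$. If $k=2$, then $f$ is an embedding onto a Delaunay hypersurface.
\item[(iii)] If $f(M)$ lies in a half-space, then it is symmetric about a hyperplane parallel to the boundary of that half-space.
\item[(iv)] If $k\leq4$, then $f(M)$ lies within a bounded distance of an affine subspace $\Pi$ of dimension at most $k-1$, and it is invariant under all isometries of $\bR^4$ that fix $\Pi$ pointwise.
\end{enumerate}
\end{theorem}

The topological hypothesis holds whenever $M$ is the interior of a compact manifold with boundary. In particular, $\bR^3$ has no proper immersion into $\bR^4$ with constant positive scalar curvature, and the only such immersions of $\bS^2\times\bR$ are those of Delaunay type.

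\begin{remark}\label{sharp}
For $n\geq4$, the cylinder $\bS^2\times\bR^{n-2}\subseteq\bR^{n+1}$ has constant positive scalar curvature and a single end, which is not close to any ray. In $\bR^4$, the cylinder $\bS^1\times\bR^2$ shows that (i) and (ii) fail both for $R=0$ and for constant mean curvature. For surfaces of constant mean curvature in $\bR^3$, embeddedness cannot simply be dropped from (ii), as the nodoids show.
\end{remark}

\begin{remark}
For surfaces, it is also shown in \cite{KKS} that every end converges to an unduloid. We do not prove such a convergence here, nor do we treat complete immersions that are not proper.
\end{remark}

Our proof follows the general plan of \cite{Meeks,KKS}, and there are two difficulties. The first is that Meeks confines an end by an argument with linked loops in $\bR^3$, which does not carry over to $\bR^4$. We use the intrinsic geometry instead. Since the work of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY}, three-manifolds with $R\geq6$ are known to be thin, and $\mu$-bubbles provide cross-sections of bounded diameter arbitrarily far out in each end. A height estimate then keeps the part between two cross-sections close to the segment joining them. This gives (i); see Claim \ref{rays}.

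The second difficulty is that reflection needs an inside, which an immersion need not have. The filling theorem of \cite{YYZ} builds one level by level, starting from an extremum of a linear height function. This works for compact caps and yields our height estimate. It cannot work for the whole of $M$, because that very estimate shows that no linear function has compact superlevel sets. We therefore bend the ends by a small angle, fill the bent hypersurface, and bend back; see Claim \ref{bend}. The bending destroys the equation, but it preserves the open curvature condition on which the filling depends.

We mention some further related work. Filling by hyperplane sections goes back to Gromov \cite{Gromov}. Fillings of closed two-convex hypersurfaces were also obtained by Huisken--Sinestrari \cite{HS}. Another approach to Yau's problem is due to Li \cite{Li}, and Alencar--Batista \cite{AB} treat closed hypersurfaces of product spaces by reflection in a filling. On the noncompact side, Okayasu \cite{Okayasu} constructed equivariant examples in higher dimensions, and Cheng--Rosenberg \cite{CR} obtained height estimates and topological obstructions in products. For rigidity under stability, or when the mean curvature is constant as well, see \cite{ASZ,Nunez}.

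In section \ref{prelim}, we fix the notation and collect the facts that we need. In section \ref{height section}, we construct fillings and prove the height estimate. Theorem \ref{main} is proved in section \ref{ends}.

\section{Preliminaries}\label{prelim}

Throughout, $f:M\to\bR^4$ is a proper immersion of a connected noncompact three-manifold with constant positive scalar curvature. The induced metric is complete, and after a dilation we have $R=6$.

For a unit normal $\nu$, let $A=d\nu$, and let $S_1,S_2,S_3$ be the elementary symmetric functions of the principal curvatures. The Gauss equation reads
\[
S_1^2-|A|^2=2S_2=6.
\]
Hence $S_1$ never vanishes, and there is a unique global choice of $\nu$ with $S_1>0$. For the unit sphere, this is the outward normal. Since $S_1>|A|$, the Newton tensor satisfies
\begin{equation}\label{P}
P:=S_1I-A>0.
\end{equation}
Equivalently, the sum of any two principal curvatures is positive. The inequalities $S_1^2\geq3S_2$ and $S_2^2\geq3S_1S_3$ give $S_1\geq3$ and $S_3\leq1$.

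For a unit vector $a$, we write $x_a=\langle f,a\rangle$ and $\nu_a=\langle\nu,a\rangle$. Let $L=P^{ij}\nabla_{ij}$. From $\nabla_{ij}f=-A_{ij}\nu$, the Codazzi equations and $P^{ij}\nabla_lA_{ij}=\nabla_lS_2=0$, we obtain
\begin{equation}\label{L}
Lx_a=-6\nu_a,\qquad L\nu_a=-q\,\nu_a,\qquad q:=3S_1-3S_3\geq6.
\end{equation}

By \eqref{P} the equation $S_2=3$ is elliptic, so its solutions are real analytic \cite{Morrey}. Suppose that two solutions are tangent at a point and have the same normal there. Write them as graphs over the common tangent plane. Since \eqref{P} is a convex condition on $A$, their difference satisfies a linear elliptic equation near that point. Thus the strong maximum principle and the Hopf boundary lemma apply.

The following estimate is due to Rosenberg \cite{Rosenberg}.

\begin{lemma}\label{graph}
Let $N\subseteq M$ be open and relatively compact. If $x_a=c$ on $\partial N$ and $\nu_a\geq0$ in $N$, then $x_a\leq c+1$ in $N$.
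\end{lemma}

\begin{proof}[Proof of Lemma \ref{graph}]
By \eqref{L}, $L(x_a-c-\nu_a)=(q-6)\nu_a\geq0$. Since $x_a-c-\nu_a\leq0$ on $\partial N$, we get $x_a-c\leq\nu_a\leq1$ in $N$.
\end{proof}

Next, we remove multiple coverings. We call $f$ \emph{reduced} if distinct points of $M$ determine distinct germs of hypersurfaces in $\bR^4$. A point $p$ is \emph{simple} if $f^{-1}(f(p))=\{p\}$.

\begin{lemma}\label{reduced}
The map $f$ is a finite covering $M\to M'$ followed by a proper reduced immersion. If $f$ is reduced, then:
\begin{enumerate}
\item[(a)] almost every point of $M$ is simple;
\item[(b)] if an isometry $\rho$ of $\bR^4$ carries the germ at $p$ to the germ at $p^*$, then there is a unique isometry $\tau$ of $M$ with $f\circ\tau=\rho\circ f$ and $\tau(p)=p^*$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{reduced}]
Let $\mathcal G$ be the space of germs of analytic hypersurfaces of $\bR^4$, with the germs of each hypersurface forming an open set. It is Hausdorff by unique continuation, and it carries the induced Riemannian metric. The natural map $M\to\mathcal G$ is a local isometry. As $M$ is complete, this map is a covering of a connected component $M'$ of $\mathcal G$. Properness of $f$ implies that the covering is finite and that $M'\to\bR^4$ is proper.

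Now let $M=M'$. Locally there are only finitely many sheets, and two distinct analytic germs meet in a set of measure zero in each. This proves (a). For (b), note that $\rho$ acts isometrically on $\mathcal G$ and permutes its components.
\end{proof}

Passing from $M$ to $M'$ increases neither the first Betti number nor the number of ends, and each end of $M$ is mapped into an end of $M'$. Moreover, Delaunay hypersurfaces are simply connected. So it suffices to prove Theorem \ref{main} for $M'$, and \emph{from now on we assume that $f$ is reduced}.

We shall quote two results. The first is the $\mu$-bubble diameter estimate of Chodosh and Li \cite{CL1,CL2}, in the following form.

\begin{lemma}\label{bubble}
There is a universal constant $D$ with the following property. In a complete, connected, oriented, noncompact three-manifold with $R\geq6$, every compact set lies in the interior of a compact connected smooth domain, each of whose boundary components has diameter at most $D$.
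\end{lemma}

The second is a consequence of Howard's rolling theorem \cite{Howard}. See Lemma 2.2 and Corollary 2.3 in the first version of \cite{YYZ}, and also \cite[Lemma 3.3]{AB}.

\begin{lemma}\label{homotopy}
Let $X_t:\Sigma\to\bR^3$, $t_1\leq t\leq t_2$, be a smooth family of immersions of a closed surface, with positive mean curvature with respect to a smooth family of unit normals $\mu_t$. Suppose that $X_{t_2}$ extends to an immersion $G_{t_2}$ of a compact three-manifold $\Delta$ with $\partial\Delta=\Sigma$ and outward normal $\mu_{t_2}$. Then $G_{t_2}$ belongs to a continuous, piecewise smooth family of immersions $G_t:\Delta\to\bR^3$ that extend $X_t$ and have outward normal $\mu_t$.
\end{lemma}

Finally, we recall the rotational examples of \cite{Leite}.

\begin{lemma}\label{rotational}
If $f(M)$ is invariant under all rotations about a line, then $f$ is an embedding onto a Delaunay hypersurface.
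\end{lemma}

\begin{proof}[Proof of Lemma \ref{rotational}]
The rotation fields are tangent to $M$ at simple points, and hence everywhere. So, away from the axis, $M$ is generated by a unit speed curve $(r(s),z(s))$, where $r$ is the distance to the axis. The principal curvature $\pm\dot z/r$ is double, so $\dot z\neq0$ by \eqref{P}. The equation $R=6$ reads $1-\dot r^2-2r\ddot r=3r^2$. It has the first integral
\[
\dot z^2=1-\dot r^2=r^2+\frac{\mu}{r},\qquad \mu\in\bR.
\]
If $\mu=0$, then $M$ contains a piece of a unit sphere. By the proof of Lemma \ref{reduced} it is that sphere, contrary to noncompactness. If $\mu<0$, then the curve reaches $r^3=-\mu$ at a finite value of $s$, and $\dot z=0$ there, which is impossible. Thus $\mu>0$. Then $r$ is positive and periodic, possibly constant, and $|\dot z|$ is bounded away from zero. This is a Delaunay hypersurface. Its germs form a component of $\mathcal G$, which must be $M$.
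\end{proof}

\section{The height estimate}\label{height section}

In this section, we bound the height of compact caps of $M$. No topological assumption is needed here.

Let $\phi:N\to U$ be a proper immersion of a three-manifold without boundary into an open set $U\subseteq\bR^4$, with unit normal $\nu$. A \emph{filling} of $\phi$ over $U$ is a proper immersion $F:W\to U$ of a four-manifold with $\partial W=N$, such that $F|_N=\phi$ and $\nu$ points outward. We need the following noncompact version of the filling theorem of \cite{YYZ}. The proof follows their sweeping construction, and the device of displacing a critical value is taken from \cite{AB}.

\begin{proposition}\label{filling}
Let $\phi:N\to\bR^4$ be an immersion with a unit normal for which $P>0$. Let $b$ be a unit vector, $h=\langle\phi,b\rangle$ and $t_0\in[-\infty,\infty)$. Suppose that $h>t_0$, that $\{h\geq t\}$ is compact for every $t>t_0$, and that all critical points of $h$ are nondegenerate and simple. Then $\phi$ has a filling over $\{\langle x,b\rangle>t_0\}$.
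\end{proposition}

\begin{proof}[Proof of Proposition \ref{filling}]
We use $z=\langle x,b\rangle$ as the vertical coordinate. For a regular value $t$, a \emph{filling down to $t$} is a compact four-manifold with corners, immersed in $\{z\geq t\}$, whose boundary has two faces. The lateral face is $\{h\geq t\}$, mapped by $\phi$ with outward normal $\nu$. The bottom face is mapped into $\{z=t\}$. For $t>\max h$ we start with the empty filling. The critical values are discrete in $(t_0,\infty)$, so it suffices to extend a filling across an interval of regular values and across a critical value. The increasing union is then the required filling.

\emph{Regular values.} Consider a regular level of $h$ as a surface in $\bR^3$, oriented by the horizontal part of $\nu$. Its mean curvature is
\[
\frac{P(v,v)}{|\nabla h|}>0,\qquad v=\frac{\nabla h}{|\nabla h|}.
\]
Over an interval $[t_1,t_2]$ of regular values, these surfaces form a smooth family. Apply Lemma \ref{homotopy} to the bottom face $\Delta$ at level $t_2$, and attach $\Delta\times[t_1,t_2]$ with the map $(w,t)\mapsto(G_t(w),t)$. We give the union the smooth structure pulled back from $\bR^4$. This is a filling down to $t_1$.

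\emph{A critical value.} Let the value be $0$. We describe the construction at a critical point $p$; it is carried out simultaneously, in disjoint neighborhoods, at all critical points of this level. Near $p$, the hypersurface is a graph $z=u(y)$. In horizontal Morse coordinates $y=(y',y'')$ we have $u=|y'|^2-|y''|^2$.

Since $p$ is simple, we can choose $r>0$ and a closed coordinate ball $B$ centered at $y=0$ such that $|u|<r$ on $B$, the cylinder $B\times[-r,r]$ meets $\phi(N)$ only in this graph, and $0$ is the only critical value in $[-r,r]$. Suppose that a filling down to $r$ is given.

Let $\chi\geq0$ be a nonincreasing function of $|y|$, equal to $1$ near $0$ and supported in the interior of $B$. Replace $u$ by $u'=u-2\eps\chi$. For small $\eps\in(0,r)$, we have $|u'|<r$ on $B$, the modified hypersurface has $P>0$, and the only change in the critical points is that their value $0$ becomes $-2\eps$. By the regular case, the given filling extends to a filling $F':W'\to\bR^4$ of the modified hypersurface down to $-\eps$. It remains to restore $u$.

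If $\nu(p)=b$, then $W'$ lies locally below the graph of $u'$. We attach the region $\{y\in B,\ u'\leq z\leq u,\ z\geq-\eps\}$ along that graph, and we are done.

If $\nu(p)=-b$, then $W'$ lies locally above the graph, and the region has to be removed. Put
\[
I=\{y\in\operatorname{int}B,\ -\eps\leq z<r,\ z>u'(y)\},\qquad
S=\{y\in\operatorname{int}B,\ z=u'(y)\geq-\eps\}.
\]
The set $I$ is contractible and misses the image of the lateral face. So $F'$ is a proper local homeomorphism over $I$, and therefore a trivial covering.

The set $S$ is connected. Indeed, $A(p)$ is the Hessian of $u$, so $P>0$ implies that $y'$ has at least two coordinates. Any point of $\{u'\geq-\eps\}$ can be moved within this set to $\{y''=0\}$ by a rotation that keeps $|y|$ fixed. In $\{y''=0\}$, the set is a spherical shell of dimension at least two.

It follows that all of $S$, regarded as part of the lateral face, is adjacent to a single sheet over $I$. That sheet together with $S$ is an open subset of $W'$, mapped homeomorphically onto $I\cup S$. We delete from it the points with $z<u(y)$. What remains of $W'$ is a filling of the original hypersurface down to $-\eps$.
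\end{proof}

\begin{remark}\label{generic}
Suppose that almost every point of $N$ is simple. Then the hypothesis on critical points holds for almost every $b$. Indeed, it suffices that $\pm b$ be regular values of the Gauss map and lie outside the image of the non-simple points, and both exceptional sets have measure zero.
\end{remark}

We now carry the Alexandrov function of \cite{KKS} over to fillings. Let $N\subseteq M$ be open, and let $F:W\to U$ be a filling of $f|_N$, where $U$ is $\bR^4$ or an open half-space. Let $a$ be a unit vector and $p\in N$. If $\nu_a(p)\leq0$, we set $\ell_a(p)=0$. Otherwise, we let $\ell_a(p)\in(0,\infty]$ be the supremum of all $s>0$ such that the segment from $f(p)$ to $f(p)-sa$ lifts to a path which starts at $p$ and then stays in the interior of $W$. Define
\[
\alpha_a(p)=x_a(p)-\tfrac12\ell_a(p)\in[-\infty,\infty).
\]
If $0<\ell_a(p)<\infty$, then by properness either the segment of length $\ell_a(p)$ ends on $\partial U$, or its lift ends at a point $p^*\in N$. In the second case we call $p$ \emph{paired}. We also call $p$ paired, with $p^*=p$, if $\ell_a(p)=0$.

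\begin{lemma}\label{Alexandrov}
The function $\alpha_a(p)$ has the following properties.
\begin{enumerate}
\item[(a)] It is upper semicontinuous in $(p,a)$.
\item[(b)] Suppose that $\alpha_a$ has a local maximum at a paired point $p$, with value $c$. Let $\rho$ be the reflection in $\{\langle x,a\rangle=c\}$. Then there is an isometric involution $\tau$ of $M$ with $f\circ\tau=\rho\circ f$ and $\tau(p)=p^*$.
\item[(c)] Suppose that $p$ is paired and $\nu_a\not\equiv0$. If $a_j\to a$, then there are $p_j\to p$ with $\liminf\alpha_{a_j}(p_j)\geq\alpha_a(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Alexandrov}]
(a) If $\nu_a(p)>0$, the lift leaves $\partial W$ transversally. So a lift of any length less than $\ell_a(p)$ persists under small changes of $p$ and $a$. Hence $\ell$ is lower semicontinuous there, and it is trivially so where it vanishes.

(b) By Lemma \ref{reduced}, it suffices to show that $\rho$ carries the germ at $p$ to the germ at $p^*$. The isometry obtained is an involution because $f$ is reduced.

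Suppose first that $\ell_a(p)>0$. The map $F$ is injective on the compact lifted segment, and hence on a neighborhood of it, which we identify with its image. Lifts of nearby segments stay in this neighborhood as long as they exist. For $p'$ near $p$ we have $\ell_a(p')\geq2(x_a(p')-c)$. So the mirror image of the sheet through $p$ lies in $W$ near $p^*$. It passes through $p^*$, and is therefore tangent to $\partial W$ there. Its normal has negative $a$-component, while $\nu_a(p^*)\leq0$ because the segment arrives from the interior. Thus the two normals agree, and the sheets coincide by the strong maximum principle.

The case $\nu_a(p)<0$ cannot occur. For then $\alpha_a=x_a$ near $p$, so $x_a$ has a local maximum with $\nu(p)=-a$. This gives $A(p)\leq0$, contrary to $S_1>0$.

If $\nu_a(p)=0$, write a neighborhood of $p$ in $W$ as the region below a graph $u(y,z)$ over the tangent plane, where $z=\langle x,a\rangle-c$ and $p$ is the origin. At points of the graph with small $z>0$ we have $\ell_a\geq2z$, and so
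\[
w(y,z):=u(y,-z)-u(y,z)\geq0.
\]
Since $w=0$ on $\{z=0\}$ and $\partial_zw(0)=0$, the Hopf lemma gives $w\equiv0$ near the origin.

(c) If $\ell_a(p)>0$, transversality gives $p_j\to p$ with $f(p_j)$ on the line through $f(p^*)$ in the direction $a_j$. The lift of the segment from $f(p_j)$ to $f(p^*)$ either meets $\partial W$ before its end or ends at $p^*$. In both cases $\ell_{a_j}(p_j)\leq|f(p_j)-f(p^*)|$, which tends to $\ell_a(p)$.

If $\nu_a(p)<0$, take $p_j=p$. If $\nu_a(p)=0$, then $p$ is a limit of points with $\nu_a<0$. Otherwise \eqref{L}, the strong maximum principle and analyticity would give $\nu_a\equiv0$. A diagonal choice among these points gives $p_j\to p$ with $\nu_{a_j}(p_j)<0$, so that $\alpha_{a_j}(p_j)=x_{a_j}(p_j)\to x_a(p)$.
\end{proof}

We can now extend the height estimate of \cite{Meeks,Rosenberg} to immersed caps.

\begin{theorem}\label{height}
If $N$ is a relatively compact connected component of $\{x_a>t\}$ in $M$, then $x_a\leq t+2$ in $N$.
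\end{theorem}

\begin{proof}[Proof of Theorem \ref{height}]
Let $p\in N$ and $0<\eta<x_a(p)-t$. For $b$ close to $a$, we have $x_b<t+\eta$ on $\partial N$, so the component of $\{x_b>t+\eta\}$ containing $p$ lies in $N$. It is therefore enough to prove the estimate for almost every direction. By Lemma \ref{reduced}, Remark \ref{generic} and Proposition \ref{filling}, we may assume that $f|_N$ has a filling over $\{\langle x,a\rangle>t\}$.

Put $m=\max_Nx_a$ and $c_0=(m+t)/2$. Suppose that $\alpha_a>c_0$ somewhere. Since $\alpha_a\leq x_a$ and $N\cap\{x_a\geq c_0\}$ is compact, $\alpha_a$ attains its maximum $c>c_0$ at some point $p$. This point is paired, since otherwise $\ell_a(p)=x_a(p)-t$ and $\alpha_a(p)\leq c_0$.

Let $\tau$ be the involution from Lemma \ref{Alexandrov}(b). The set $\tau(N)$ is connected, it contains $p^*\in N$, and on it $x_a\geq2c-m>t$. Hence $\tau(N)\subseteq N$, and so $\tau(N)=N$. But then $x_a\geq2c-m>t$ on $N$. Thus $\partial N$ is empty and $M=N$ is compact, a contradiction.

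We conclude that $\alpha_a\leq c_0$ on $N$. In particular, $\nu_a>0$ on $N\cap\{x_a>c_0\}$. Lemma \ref{graph} gives $m\leq c_0+1$, that is, $m\leq t+2$.
\end{proof}

\section{The geometry of the ends}\label{ends}

In this section, we assume that $M$ has finite first Betti number and $k<\infty$ ends.

\begin{proof}[Proof of Theorem \ref{main}]
We begin with (i).

\begin{claim}\label{rays}
Each end has a neighborhood whose image lies within distance $D+2$ of a ray.
\end{claim}

\begin{proof}[Proof of Claim \ref{rays}]
Choose a compact domain $K\subseteq M$ which separates the $k$ ends and for which $H_1(K;\bR)\to H_1(M;\bR)$ is onto. Lemma \ref{bubble} gives an exhaustion $\Omega_0\subseteq\Omega_1\subseteq\cdots$ by compact connected domains containing $K$ in their interiors, whose boundary components have diameter at most $D$. Fix an end, let $E_j$ be the component of $M\setminus\Omega_j$ containing it, and let $\Sigma_j=\partial E_j$.

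The surface $\Sigma_j$ is connected. Otherwise, since $E_j$ and $\Omega_j$ are both connected, some loop would cross a component of $\Sigma_j$ exactly once. This is impossible, because $M$ is oriented and every loop is homologous over $\bR$ to a cycle in $K$.

The set $N_j=\overline{E_0}\setminus E_j$ is compact, since $E_0$ contains only one end, and its boundary lies in $\Sigma_0\cup\Sigma_j$. Choose $q_j\in f(\Sigma_j)$. For a unit vector $a$, let $t$ be the maximum of $x_a$ on $\Sigma_0\cup\Sigma_j$. Every component of $\{x_a>t\}$ which meets $N_j$ is contained in $N_j$. By Theorem \ref{height},
\[
x_a\leq t+2\leq\max\{\langle q_0,a\rangle,\langle q_j,a\rangle\}+D+2\quad\text{on }N_j.
\]
As this holds for all $a$, the set $f(N_j)$ lies within distance $D+2$ of the segment from $q_0$ to $q_j$.

By properness $|q_j|\to\infty$. Along a subsequence, $q_j/|q_j|$ converges to a unit vector $e$. Every point of $E_0$ belongs to $N_j$ for all large $j$. So $f(E_0)$ lies within distance $D+2$ of the ray from $q_0$ in the direction $e$.
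\end{proof}

\begin{remark}
The bound on the cross-sections $\Sigma_j$ is what fails for $\bS^2\times\bR^{n-2}$ and for $\bS^1\times\bR^2$.
\end{remark}

Let $e_1,\dots,e_m$, with $m\leq k$, be the distinct directions of these rays. They are exactly the limit points of $f/|f|$ at infinity. For some $C$, the image $f(M)$ lies in the closed $C$-neighborhood $\cN$ of the union of the rays $\{se_i:s\geq0\}$.

There is no unit vector $a$ with $\langle e_i,a\rangle<0$ for all $i$. For such an $a$, all superlevel sets of $x_a$ would be compact, and Theorem \ref{height} would fail for $t=\max x_a-3$. Hence
\begin{equation}\label{balance}
0\ \text{lies in the convex hull of}\ e_1,\dots,e_m.
\end{equation}
In particular $k\geq m\geq2$, and the span $V$ of the $e_i$ has dimension at most $m-1$.

In the next two claims, $a$ is a unit vector such that
\begin{equation}\label{half}
\langle e_i,a\rangle\leq0\quad\text{for all }i.
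\end{equation}

\begin{claim}\label{bend}
Under \eqref{half}, the immersion $f$ has a filling over $\bR^4$.
\end{claim}

\begin{proof}[Proof of Claim \ref{bend}]
Choose closed circular cones $\mathcal C_i$ about the directions $e_i$ that meet only at the origin. Using cutoff functions, choose a smooth vector field $Y$ on $\bR^4$ with at most linear growth such that, for $x\in\mathcal C_i$ and $|x|\geq1$,
\[
Y(x)=\begin{cases}\langle x,a\rangle e_i-\langle x,e_i\rangle a&\text{if }\langle e_i,a\rangle=0,\\[2pt] 0&\text{if }\langle e_i,a\rangle<0.\end{cases}
\]
Let $\Psi_\delta$ be the flow of $Y$, and put $\phi=\Psi_\delta\circ f$ for small $\delta>0$.

Outside a fixed ball, $\Psi_\delta$ agrees on the $i$-th arm of $\cN$ either with the identity or with a rotation that takes $e_i$ to $\cos\delta\,e_i-\sin\delta\,a$. On the fixed ball, $\Psi_\delta$ tends to the identity in $C^2$ as $\delta\to0$. By properness, only a compact part of $M$ is mapped into that ball. So for small $\delta$, the immersion $\phi$ satisfies $P>0$ everywhere, with respect to the normal corresponding to $\nu$.

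All the directions of the ends of $\phi$ have negative inner product with $a$. Therefore $\langle\phi,b\rangle$ has compact superlevel sets for every $b$ near $a$. Moreover, $\phi$ has the same simple points as $f$. By Remark \ref{generic} and Proposition \ref{filling} with $t_0=-\infty$, the immersion $\phi$ has a filling $\widetilde F$ over $\bR^4$. Since $\Psi_\delta$ is a diffeomorphism of $\bR^4$, the map $\Psi_\delta^{-1}\circ\widetilde F$ is a filling of $f$.
\end{proof}

\begin{remark}
No lower bound for $P$ at infinity is needed, because the ends are moved rigidly. This is why the theorem requires no curvature bound.
\end{remark}

We now adapt the tilting argument of \cite{KKS} to this filling.

\begin{claim}\label{mirror}
Under \eqref{half}, the set $f(M)$ is symmetric about a hyperplane orthogonal to $a$.
\end{claim}

\begin{proof}[Proof of Claim \ref{mirror}]
We form the Alexandrov functions with the filling of Claim \ref{bend}. Since $U=\bR^4$, every point at which such a function is finite is paired. Take a closed ball $B$ so large that $\cN\setminus B$ splits into $m$ disjoint arms. Let $M_i$ be the preimage of the $i$-th arm, and let $K=f^{-1}(B)$. Then $K$ is compact, $M_i$ is open, and $\partial M_i\subseteq K$.

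We first show that $\nu_a<0$ somewhere. By \eqref{balance} and \eqref{half}, some $e=e_i$ is orthogonal to $a$. On $\overline{M_i}$, the function $x_a$ is bounded, while $x_e$ is proper and takes all large values. So for large $T$, the function
\[
x_a+\tfrac12(x_e-T)^2
\]
attains its minimum over $\overline{M_i}$ at a point of $M_i$. At this point, $\xi=a+(x_e-T)e$ is normal to $M$, and the trace of the Hessian gives $\langle\xi,\nu\rangle S_1\leq1$. As $|\xi|\geq1$ and $S_1\geq3$, we must have $\nu=-\xi/|\xi|$, so that $\nu_a<0$. In particular, $\nu_a\not\equiv0$ and $\sup\alpha_a>-\infty$.

By Lemma \ref{Alexandrov}(b), it suffices to prove that $\alpha_a$ attains its supremum. Suppose that it does not. If $\langle e_i,a\rangle<0$, then $\alpha_a\leq x_a$ tends to $-\infty$ at infinity in $M_i$. Hence there are an index $i$, with $e:=e_i$ orthogonal to $a$, and a point $p\in M_i$ such that
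\begin{equation}\label{far}
\alpha_a(p)>\max_K\alpha_a.
\end{equation}

For small $\eps>0$, put $a_\eps=\cos\eps\,a-\sin\eps\,e$. The function $\alpha_{a_\eps}\leq x_{a_\eps}$ tends to $-\infty$ at infinity in $\overline{M_i}$, so it attains its maximum over $\overline{M_i}$. By parts (a) and (c) of Lemma \ref{Alexandrov},
\[
\limsup_{\eps\to0}\,\max_K\alpha_{a_\eps}\leq\max_K\alpha_a,\qquad
\liminf_{\eps\to0}\,\sup_{M_i}\alpha_{a_\eps}\geq\alpha_a(p).
\]
In view of \eqref{far}, for small $\eps$ the maximum is finite and is attained in the open set $M_i$.

Lemma \ref{Alexandrov}(b) now shows that $f(M)$ is symmetric about a hyperplane orthogonal to $a_\eps$. The linear part of this reflection must permute $e_1,\dots,e_m$. But it takes $e$ to $\cos2\eps\,e+\sin2\eps\,a$, which violates \eqref{half}. This contradiction proves the claim.
\end{proof}

If $f(M)\subseteq\{\langle x,a\rangle\leq c\}$, then \eqref{half} holds. So Claim \ref{mirror} gives (iii).

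Now let $k\leq4$, so that $V^\perp\neq\{0\}$. The orthogonal projection $Z$ of $f(M)$ to $V^\perp$ is bounded. Let $z_0$ be the center of the smallest closed ball of $V^\perp$ containing $Z$, and put $\Pi=z_0+V$. Every unit vector $a\in V^\perp$ satisfies \eqref{half}. The reflection given by Claim \ref{mirror} preserves $Z$, and hence fixes $z_0$. Thus $f(M)$ is symmetric about every hyperplane containing $\Pi$. These reflections generate the group of isometries fixing $\Pi$ pointwise, and $\dim\Pi\leq k-1$. This proves (iv).

Finally, we have seen that $k\geq2$. If $k=2$, then $\Pi$ is a line, and Lemma \ref{rotational} completes the proof of (ii).
\end{proof}

\end{document}
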